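# The true self-avoiding walk with site repulsion: the stationary scaling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-dimensional true self-avoiding walk of Amit, Parisi and Peliti, started from its stationary random profile, converges under $n^{2/3}$ scaling to the true self-repelling motion. Its local time profiles converge to the Brownian web, and its mean square displacement is of order $n^{4/3}$. The same holds for the finite-range edge-repelling walks of Erschler, Tóth and Werner throughout their conjectured universality regime. The proof does not use a Markovian Ray–Knight description, which these walks lack.

## 1. Introduction

Fontes, Isopi, Newman and Ravishankar [FINR] asked whether convergence to the Brownian web can be used to prove convergence of discrete self-repelling walks to the continuum motion of Tóth and Werner [TW].

The original discrete model is the *true self-avoiding walk* of Amit, Parisi and Peliti [APP]. Given $\beta>0$ and an initial profile $h_0:\mathbb Z\to\mathbb Z$, put $X_0=0$ and $h_n(x)=h_0(x)+\#\{0\le k<n:X_k=x\}$. The walk moves according to
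$$\mathbb P(X_{n+1}=X_n\pm1\mid\text{past})\ \propto\ e^{-\beta h_n(X_n\pm1)}.\tag{1}$$
Its displacement has been predicted to be of order $n^{2/3}$ since the 1980s.

Erschler, Tóth and Werner [ETW] placed this walk in a larger family. Let $L_n$ be the local time on edges, including an initial profile, and let $\nabla L(x)=L(x+\frac12)-L(x-\frac12)$. For an even, finitely supported kernel $\alpha$, the walk steps right with probability
$$\frac{e^{D}}{e^D+e^{-D}},\qquad D=-\sum_z\alpha(z)\nabla L_n(X_n+z).\tag{2}$$
For positive definite $\alpha$ they found a stationary Gibbs law for $\nabla L$. Repulsion of strength $b$ from nearest edges and $a$ from next-nearest edges corresponds to $\alpha(0)=a+b$ and $\alpha(\pm1)=a$. They conjectured that the true self-repelling motion is the scaling limit whenever $-b/3<a<b$, which is the condition $\hat\alpha>0$. The walk (1) is the critical case $a=b$.

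### Previous results

- For nearest-edge repulsion ($a=0$), Tóth [T] found the $n^{2/3}$ scaling and Kosygina and Peterson [KP] proved the functional limit theorem.
- Newman and Ravishankar [NR] treated a lattice-filling model built from coalescing random walks. Tóth and Vető [TV] treated a continuous-time variant of (1).
- Kosygina, Marêché, Mountford and Peterson [KMMP] showed in general how to deduce a functional limit theorem from a joint Ray–Knight theorem.

In all the models treated in these papers, suitable local times at inverse local times form a Markov chain in space. That structure is lost for (1), and for (2) with a longer-range kernel. To my knowledge the exponent $2/3$ was not known for these walks, even in the stationary regime.

For their continuous analogue, the self-repelling Brownian polymer, the best stationary bounds I know are $t^{5/4}\lesssim \mathbb EX_t^2\lesssim t^{3/2}$. They are due to Tarrès, Tóth and Valkó [TTV], and the lower one holds in the Laplace sense.

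### The limit

Let $(B_q)_{q\in\mathbb R^2}$ be the paths of the Brownian web. The path from $q=(x_q,y_q)$ runs in the direction of increasing $x$. Write $p\prec q$ if either $x_p<x_q$ and $B_p(x_q)<y_q$, or $x_q<x_p$ and $B_q(x_p)>y_p$. Put
$$\mathcal T(q)=\mathrm{Leb}\{p:0\prec p\prec q\}-\mathrm{Leb}\{p:q\prec p\prec 0\}.$$
The *stationary true self-repelling motion* is the continuous plane-filling curve $\gamma=(\mathcal X,\mathcal H)$ with $\gamma(\mathcal T(q))=q$ for almost every $q$. See [TW, Section 10], [NR] and [Mar].

### The new result

Write $H_n=h_n(X_n)$.

**Theorem 1.** *Let $\beta>0$ and $h_0(0)=0$. Let the increments of $h_0$ be independent with law proportional to $e^{-\beta k^2/2}$ on $\mathbb Z$, and let $\kappa^2$ be their variance. Then the walk (1) satisfies*
$$\Big(\kappa^{2/3}n^{-2/3}X_{\lfloor nt\rfloor},\ \kappa^{-2/3}n^{-1/3}H_{\lfloor nt\rfloor}\Big)_{t\ge0}\ \Longrightarrow\ (\mathcal X_t,\mathcal H_t)_{t\ge0}$$
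*locally uniformly. The same holds, with another $\kappa>0$, for every walk (2) with $\hat\alpha>0$ started from its Gibbs profile.*

Theorem 2 below is more general. It also gives convergence to the Brownian web and the order of $\mathbb EX_n^2$.

The initial law must be absolutely continuous with respect to the stationary one. **The case $h_0\equiv0$ is not covered**, and neither is the Brownian polymer.

### Method

In the stationary regime, each single profile has an explicit law. The difficulty is the joint law of profiles at different times. We determine it in four steps.

1. An energy estimate shows that the two sides of a vertical line become independent (Section 3).
2. An identity for excursions shows that profiles at different heights decorrelate. The same identity gives the sharp displacement bound (Section 4).
3. These properties force the profiles to be coalescing Brownian motions (Section 5).
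4. The walk is recovered from its profiles (Section 6).

I use several known ideas. The view of self-repelling walks as lifted Markov chains appears in [Mag, EL]. The flux argument of Section 3 is in the spirit of [HS]. Section 4 uses the forward–backward martingale decomposition of [LZ]. The last step is in the spirit of [NR, KP].

## 2. A common form of the models

### 2.1. Definition

A spin configuration is an element $\xi\in\mathbb Z^{\mathbb Z}$, and $\theta$ denotes the shift. We use two geometries.

| Type | Gradient $g_i(\xi)$ | Move $v_x$ | Reflection |
|---|---|---|---|
| site | $\xi(i)$ | $\delta_{x-1}+\delta_x$ | $\xi(i)\mapsto-\xi(-1-i)$ |
| edge | $\xi(i)+\xi(i+1)$ | $\delta_x$ | $\xi(i)\mapsto-\xi(-i)$ |

In both, $g_i(v_x)=\mathbf 1\{i\in\{x-1,x\}\}$.

Call a law $\pi$ on configurations *admissible* if it is a stationary Markov chain of finite order such that:

- all cylinders have positive probability, and $\xi(0)$ has all moments;
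- it is invariant under the reflection;
- it is absolutely regular (beta-mixing) at an exponential rate;
- in the site type, it is a product measure.

Fix $R\ge2$ larger than the order. For any finite interval $W\supset[x-R,x+R]$, put
$$\rho_x(\xi)=\frac{\pi\big((\xi-v_x)|_W\big)}{\pi(\xi|_W)}.$$
This does not depend on $W$.

A *state* is $\omega=(e,\sigma,\xi,y)$. Here $e\in\mathbb Z+\frac12$ is the edge just crossed, $\sigma=\pm1$ is the direction of crossing, and $y\in\mathbb Z$. The position is $X=e+\sigma/2$. The profile $h$ is defined by
$$h(0)=y,\qquad h(i+1)-h(i)=g_i(\xi)-\sigma\mathbf 1\{e=i+\tfrac12\}.$$

The two incoming states
$$(x-\tfrac12,+,\hat\xi,y),\qquad(x+\tfrac12,-,\hat\xi-v_x,y)$$
have the same position and profile. We call $(x,\hat\xi,y)$ their *visit*. From either one, the chain moves to
$$(x+\tfrac12,+,\hat\xi,y')\quad\text{or}\quad(x-\tfrac12,-,\hat\xi-v_x,y'),\qquad y'=y+\mathbf 1\{x=0\},$$
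with odds $1:\rho_x(\hat\xi)$. Let $P$ be the transition operator.

A step at $x$ adds $\delta_x$ to the profile. It reads only the spins in $[x-R,x+R]$, and it changes at most the spins at $x-1$ and $x$.

**The walk (1).** Take the site type, with one-site law proportional to $e^{-\beta k^2/2}$. Then
$$\rho_x(\hat\xi)=e^{\beta(\hat\xi(x-1)+\hat\xi(x)-1)}=e^{\beta(h(x+1)-h(x-1))},$$
which is (1).

**The walks (2).** Take the edge type, with Gibbs weight $\exp(-2\sum_{i,j}\alpha(i-j)\xi(i)\xi(j))$. Set $\nabla L=2\hat\xi-\delta_X$. This relation is preserved by both steps, and $\rho_X(\hat\xi)=e^{-2D}$, which is (2).

This Gibbs law is admissible when $\hat\alpha>0$. By the Fejér–Riesz theorem, its energy is $2c\sum_i\xi(i)^2$, for some $c>0$, plus a sum of squares of local linear forms. So its transfer kernel on blocks satisfies $0<K(a,a')\le e^{-c|a|^2-c|a'|^2}$. Such a kernel is Hilbert–Schmidt and has a simple dominant eigenvalue, with positive eigenvectors of Gaussian decay. This gives the moments and the mixing. The law is the limit of the measures with zero boundary conditions, which gives the symmetries.

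### 2.2. The general theorem

Let $M$ be $\frac12\,\pi$ times counting measure in $(e,\sigma,y)$. The two incoming states of a visit have $M$-masses in the ratio $1:\rho_x(\hat\xi)$, as do the two outgoing states. Hence $M$ is invariant. The reversed chain chooses the incoming direction of a visit with these same odds.

Let $\mathbb P$ be the law of the two-sided chain $(\omega_n)_{n\in\mathbb Z}$ with $X_0=0$, $y_0=0$, $\xi_0\sim\pi$ and an independent uniform sign $\sigma_0$. Put
$$\kappa^2=\lim_{n\to\infty} n^{-1}\operatorname{Var}_\pi\sum_{i=1}^n g_i.$$
This is positive: given the spins outside $R\mathbb Z$, the remaining spins are independent and nondegenerate.

**Theorem 2.** *For every admissible $\pi$, the following hold under $\mathbb P$.*

1. *There are constants $0<c<C$ such that, for all $n\ge1$,*
$$cn^{4/3}\le \mathbb EX_n^2\le\mathbb E\max_{0\le k\le n}X_k^2\le Cn^{4/3}.$$
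2. *Scale the paths $h_n|_{[X_n,\infty)}$, $n\in\mathbb Z$, horizontally by $N$ and vertically by $\kappa\sqrt N$. The closure of this collection converges to the Brownian web in the topology of [FINR].*
3. *Jointly with this, the linearly interpolated curves*
$$\gamma^N(t)=\Big(\frac{X_{t\kappa N^{3/2}}}{N},\ \frac{H_{t\kappa N^{3/2}}}{\kappa\sqrt N}\Big)$$
*converge locally uniformly in law to $\gamma$. The convergence of $\gamma^N$ also holds under every law absolutely continuous with respect to $\mathbb P$.*

The initial laws in Theorem 1 differ from $\mathbb P$ by local densities. So Theorem 1 follows on taking $N=(n/\kappa)^{2/3}$.

### 2.3. Basic facts

Say that the point $q\in\mathbb Z^2$ is visited at time $n$ if $(X_n,H_n)=q$.

**Lemma 3.** *The process $(\sigma_n,\theta^{X_n}\xi_n)$ is stationary and ergodic. Almost surely, each $q\in\mathbb Z^2$ is visited at exactly one time $T(q)$. The trajectory seen from time $T(q)$ and translated by $-q$ has law $\mathbb P$.*

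*Proof.* Stationarity follows from the invariance of $M$. A step that keeps the direction has positive probability and acts as a shift. So both $\sigma$-sections of an invariant set are shift-invariant, hence $\pi$-trivial. Steps that change direction force the two sections to agree. This proves ergodicity.

The increments of $X$ have mean zero. By the recurrence theorem for ergodic integer-valued cocycles [At], every visited site is visited infinitely often in both time directions.

Suppose that $\sup_{n\ge0}X_n<\infty$ with positive probability. By the ergodic theorem, the times $n$ at which $X_n$ equals its future supremum then have positive frequency. By recurrence, $X_n$ is the same site at all these times. Along them $h_n(X_n)-h_n(X_n+1)\to\infty$, which contradicts the ergodic theorem. The same argument applies to the infimum and to negative times. Thus each $h_n(x)$ runs through all of $\mathbb Z$, which proves the second claim.

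Finally, let $E$ be an event. By stationarity, the probability that $T(q)=n$ and the recentred trajectory lies in $E$ equals $\mathbb P(T(-q)=-n,\ E)$. Sum over $n$. ∎

Summing the last assertion over $q$ gives the occupation identity
$$\mathbb E\sum_{n\in\mathbb Z}G(\omega_n)=\int G\,dM\qquad(G\ge0).\tag{3}$$
It holds equally for functions of the trajectory seen from time $n$, with the chain on the right started from $M$.

Put $\Lambda_q=h_{T(q)}$. These profiles are totally ordered, and
$$n\le T(q)\iff h_n(x_q)\le y_q.\tag{4}$$

Up to an error of at most one, $\Lambda_q-y_q$ is a partial sum of the $g_i$ under $\pi$. The standard moment inequalities and invariance principle for exponentially mixing sequences [Rio] therefore give
$$\Big\|\max_{|i|\le n}|\Lambda_q(x_q+i)-y_q|\Big\|_p\le C_p\sqrt n\qquad(p<\infty).\tag{5}$$
They also show that each rescaled $\Lambda_q$ converges to a two-sided Brownian motion. The bound (5) also holds for the profile at a fixed time, centred at the walker, and for partial sums of any bounded mean-zero local function.

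## 3. Independence across a vertical line

Fix $K$. Call $(x,y)$ *in range* if $|x|\le KN$ and $|y|\le K\sqrt N$. A *left observable* is a product
$$Y=\prod_{i=1}^kF_i\big(\Lambda_{q_i}|_{(-\infty,0]}\big),\qquad|F_i|\le1,$$
where the $q_i=(x_i,y_i)$ are distinct points in range with $x_i\le0$. Constants in this section may depend on $K$ and $k$.

For a state $\omega$, put $F(\omega)=F_i(h|_{(-\infty,0]})$ if $\omega$ visits $q_i$, and $F(\omega)=1$ if it visits none of these points. Define
$$U(\omega)=\mathbb E_\omega\prod_{n\ge0}F(\omega_n),\qquad V=P(U^2)-(PU)^2,\qquad\mathcal E(x)=\int_{\{X=x\}}V\,dM.$$
Since $U=F\cdot PU$, we have $V\le P(U^2)-U^2$. Telescoping gives
$$\mathbb E_\omega\sum_{n\ge0}V(\omega_n)\le1,\qquad\sum_x\mathcal E(x)\le1.\tag{6}$$
For the second bound, start at $T(0,y)$, let $y\to-\infty$ and use (3).

At a site $x>0$, the value of $U$ on an incoming state is its mean over the outgoing states. Writing $\mathcal E(x)$ as an integral over outgoing states gives
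$$\sum_y\int\big|U(x-\tfrac\sigma2,\sigma,\xi,y)-U(x+\tfrac\sigma2,\sigma,\xi,y)\big|^2\,d\pi\le2\mathcal E(x).\tag{7}$$

**Lemma 4 (locality).** *Let $q=(j,y_*)$ be in range, with $j\ge1$. For fixed $(e,\sigma,y)$, let $\bar U$ be the conditional expectation of $U$ under $\pi$ given the spins at sites $\le j+2R$. Then*
$$\mathbb E\,(U-\bar U)^2(\omega_{T(q)})+\mathbb E\sum_{n\ge T(q)}V(\omega_n)\mathbf 1\{X_n>j\}\le C\Big(\sqrt N\sum_{x=j+1}^{j+3R}\mathcal E(x)\Big)^{1/2}.$$

*Proof.* Call a function *left-measurable* if it does not depend on the spins beyond $j+2R$. Let $A$ be the set of states that visit $q$ or have $h(j)>y_*$. These are the states occurring at times $n\ge T(q)$, and $\mathbf 1_A$ is left-measurable.

Put $\mathcal DG=P(G^2)-F^2(PG)^2$. This is a nonnegative quadratic form in the values of $G$ at the two successor states. Also $\mathcal DU=P(U^2)-U^2\ge V$. Once all the $q_i$ have been passed, $U=\bar U=1$. Hence
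$$1-\mathbb E\,U^2(\omega_{T(q)})=\int_A\mathcal DU\,dM.\tag{8}$$

Steps at sites $x\le j$ have left-measurable probabilities. They do not change the conditional law of the spins beyond $j+2R$. So $\bar U=F\cdot P\bar U$ on $\{X\le j\}$, and Jensen's inequality gives
$$\int_A\mathcal DU\,dM\ge\int_{A\cap\{X\le j\}}\big(P(\bar U^2)-\bar U^2\big)\,dM+\int_{A\cap\{X>j\}}V\,dM.\tag{9}$$

For $e>j$, the profile on $(-\infty,j]$ depends only on $(\xi,y)$. Define
$$A'=\{(\xi,y):\ h(j)>y_*,\ \ h(x_i)\le y_i\text{ for some }i\},\qquad\langle G\rangle=\sum_y\int\mathbf 1_{A'}G\,d\pi.$$
The set $A'$ is left-measurable, and $\langle1\rangle\le C\sqrt N$ by (5).

Let $e_1=j+\frac12$. The walker leaves $\{X\le j\}$ through states $(e_1,+)$ and re-enters through states $(e_1,-)$. Telescope $\bar U^2-1$ along its sojourns in $\{X\le j\}$ after time $T(q)$. The entry and exit terms vanish outside $A'$, so they are summable. By (3), the first integral on the right of (9) equals
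$$1-\mathbb E\,\bar U^2(\omega_{T(q)})+\tfrac12\big\langle\bar U(e_1,+)^2-\bar U(e_1,-)^2\big\rangle.$$
The set of states visiting $q$ is left-measurable, so $\mathbb E(U^2-\bar U^2)=\mathbb E(U-\bar U)^2$ at $\omega_{T(q)}$. Together with (8) and (9), this bounds the left side of the lemma by
$$\big\langle|\bar U(e_1,+)-\bar U(e_1,-)|\big\rangle.\tag{10}$$

Now let $e_2=e_1+3R$. An excursion to the right of $e_2$ changes neither $y$ nor the spins at sites $\le j+2R$, and $U$ is a martingale along it. Each rightward crossing of $e_2$ is paired with the next leftward crossing. So by (3), these excursions carry $M$ on $(e_2,+)$ to $M$ on $(e_2,-)$. It follows that
$$\bar U(e_2,+)=\bar U(e_2,-).$$
Therefore (10) is at most $\sum_\sigma\langle|U(e_1,\sigma)-U(e_2,\sigma)|\rangle$. Apply Cauchy–Schwarz and (7). ∎

**Proposition 5.** *Fix $\varepsilon,\delta>0$ and put $w=\lceil\delta\sqrt N\rceil$. Let $Y$ be a left observable. Let*
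$$Z=\frac1w\sum_{u=1}^wZ_u,\qquad Z_u=\prod_{l=1}^{k}G_l\big(\Lambda_{p_l+(0,u)}|_{[\varepsilon N,\infty)}-u\big),$$
*where $|G_l|\le1$ and the $p_l$ are distinct points in range with abscissa at least $\varepsilon N$. Then $\operatorname{Cov}(Y,Z)\to0$ as $N\to\infty$.*

*Proof.* Define $U'_u,V'_u,\mathcal E'_u$ from $Z_u$ as above. Let $U'$ and $\mathcal E'$ be their averages over $u$. Raising a state by $l$ changes $U'$ by at most $2|l|/w$.

Fix a large integer $m$. By (6), there is $j\in[\varepsilon N/3,\varepsilon N/2]$ with
$$\sum_{|x-j|\le2m}\big(\mathcal E(x)+\mathcal E'(x)\big)=O(1/N).$$
Put $q=(j,-\lceil K'\sqrt N\rceil)$ and $q'=q+(m,-\lceil N^{1/4}\rceil)$.

Given $\eta>0$, choose $K'$ so that, with probability at least $1-\eta$, the point $q$ is visited before all the $q_i$ and all the $p_l+(0,u)$. This is possible by (4) and (5). They also show that $T(q')<T(q)$ with probability tending to one.

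Apply Lemma 4 to $U$ at $q$, and its mirror image to each $U_u'$ at $q'$. After averaging over $u$, the right-hand sides are $O(N^{-1/4})$.

Consider the Doob martingales of the two forward products started at $T(q)$. Their increments have conditional variances at most $V$ and $V'_u$. By (6) and Cauchy–Schwarz, their expected covariation is at most, in absolute value,
$$\Big(\mathbb E\sum_{n\ge T(q)}V\,\mathbf 1\{X_n>j\}\Big)^{1/2}+\Big(\mathbb E\sum_{n\ge T(q)}V'_u\,\mathbf 1\{X_n\le j\}\Big)^{1/2}.$$
The average of this over $u$ tends to zero. Here the event $T(q')>T(q)$ is determined by $\omega_{T(q)}$, so by (6) it contributes at most its probability to the second expectation. Thus
$$\big|\operatorname{Cov}(Y,Z)-\operatorname{Cov}\big(U(\omega_{T(q)}),U'(\omega_{T(q)})\big)\big|\le C\eta+o(1),\tag{11}$$
with an absolute constant $C$.

Both $U(\omega_{T(q)})$ and $U'(\omega_{T(q)})$ depend only on the visit. We may therefore evaluate them at its incoming state with $\sigma=+$, and regard them as functions of $\hat\xi$. By Lemma 4, the first is close in $L^2(\pi)$ to a function of the spins at sites $\le j+2R$.

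For the second, use (7) to move the walker from $j$ to $j+m$ with $(\hat\xi,y)$ fixed. Then shift the state vertically so that it visits $q'$. The shift is $O(N^{1/4})$ in $L^2(\pi)$, so both operations change $U'$ by $o(1)$. By the mirrored lemma, the result is close to a function of the spins at sites $\ge j+m-2R-1$.

The law of $\hat\xi$ is $\frac12(1+\rho_j)\pi$, whose density is a translate of a fixed local function. So these approximations also hold in probability under that law. By mixing, the second covariance in (11) tends to zero as $N\to\infty$ and then $m\to\infty$. Finally let $\eta\to0$. ∎

## 4. An excursion identity

### 4.1. Elementary functions

Let $W$ be a finite interval, $z$ a site with $[z-R,z+R]\subset W$, and $a\in\mathbb Z^W$. Put
$$\varphi=\frac{\mathbf 1\{\xi|_W=a\}}{\pi(a)},\qquad\varphi'=\frac{\mathbf 1\{\xi|_W=a-v_z\}}{\pi(a-v_z)},\qquad s=\varphi-\varphi'.$$
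Call $s$ *elementary*. It is bounded. By the Markov property, it has conditional mean zero given the spins outside $W$.

**Lemma 6.** *For every $\varepsilon>0$ there is a finite linear combination $s$ of elementary functions such that, for all $n$,*
$$\Big\|\sum_{i=0}^{n-1}(g_i-s\circ\theta^i)\Big\|_{L^2(\pi)}\le\varepsilon\sqrt n+C_\varepsilon.$$

*Proof.* If $f$ has mean zero and depends on $l$ consecutive spins, the covariance inequality for mixing sequences gives
$$\Big\|\sum_{i=0}^{n-1}f\circ\theta^i\Big\|_2\le C\sqrt{ln}\,\|f\|_4.\tag{12}$$

Divide $\mathbb Z^W$ into orbits under the moves $\pm v_z$ with $[z-R,z+R]\subset W$. A finitely supported function with mean zero on each orbit is a linear combination of elementary functions, because orbits are connected. Such functions are $L^4$-dense among functions with mean zero on each orbit: first keep finitely many orbits, then truncate and recentre on each.

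By (12), it therefore suffices to find $W$ and a function $s\in L^4$ that has mean zero on each orbit and satisfies the stated bound.

In the site type, take $W=[-R,R]$ and $s=\frac12(\xi(-1)+\xi(0))$. The map $(\xi(-1),\xi(0))\mapsto(-\xi(0),-\xi(-1))$ preserves $\pi$ and each orbit, and it changes the sign of $s$. The sum in the lemma telescopes.

In the edge type, take $W=[-l-R,l+R]$ and $s=g_0-f$, where $f=\mathbb E_\pi[g_0\mid\xi(i),|i|>l]$. Absolute regularity and the moment assumption give $\|f\|_4\le Ce^{-cl}$. Apply (12) with $l$ large. ∎

### 4.2. The identity

Fix an elementary function. After a translation, there is an integer $m$ such that its translates $s^e=s\circ\theta^{e-1/2}$, indexed by edges, have windows
$$W^e\subset(e+R,\ e+m-R).$$
Steps to the left of $e$ neither read nor change the spins in $W^e$.

A time $k$ with $(e_k,\sigma_k)=(e,-)$ starts a *left excursion*, which lasts until the next crossing of $e$. For a fixed integer $d\ge1$, let
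$$\tau_k=\min\{n\ge0:X_{k+n}\notin(e-d,e)\}.$$

Let $\chi=\min\{n\ge0:|X_n|\ge d\}$. If $\chi>t$, then $h_t(d)=h_0(d)$. So $t=\sum_{|x|<d}(h_t-h_0)(x)$ is at most $2d$ times the sum of the oscillations of $h_t$ and $h_0$ on $[-d,d]$. By (5),
$$\|\chi\|_p\le C_pd^{3/2}\qquad(p<\infty).\tag{13}$$
In particular, $\tau_k$ has all moments.

We give each left excursion a weight $r_k$. We sum over excursions from edges in a set $I$ that start in a time interval $(t_0,t_1]$. Three cases are needed.

- **(A)** $I$ is the set of edges in $(0,n)$, $t_0=T(0,y^-)$ and $t_1=T(0,y^+)$. The weight $r_k$ is the sum of $\psi(y)$ over the points $(0,y)$ visited in the excursion, where $\psi$ is finitely supported.
- **(B)** $I$ is the set of all edges, $t_0=0$, $t_1$ is deterministic, and $r_k=\tau_k$.
- **(C)** $I$ is a finite interval of edges, $t_0=0$, $t_1=T(0,y^+)$, and $r_k=\tau_k$. Here put $y^-=0$.

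Let $u^e(\xi,y)=\mathbb E_{(e,-,\xi,y)}r_0$. It depends only on $y$ and the spins to the left of $W^e$. In (B) and (C) it does not depend on $y$. Put $\Phi^e=\varphi^{e-m}u^{e-m}$, and define
$$A_t=\sum_{t_0<k\le t}\mathbf 1\{\sigma_k=-,\ e_k\in I\}\,s^{e_k}(\xi_k)\,r_k,$$
$$J_t=-\sum_{t_0<k\le t}\sigma_k\,\mathbf 1\{e_k-m\in I\}\,\Phi^{e_k}(\xi_k,y_k).$$
Let $S_t$ be $A_t$ with $r_k$ replaced by $u^{e_k}(\xi_k,y_k)$. Finally, put
$$Q=\sum_{e\in I}\sum_{y=y^-}^{y^+}\int\mathbb E_{(e,-,\xi,y)}r_0^2\,d\pi\quad\text{in (A) and (C)},$$
$$Q=(t_1+1)\int\mathbb E_{(1/2,-,\xi,0)}\tau_0^2\,d\pi\quad\text{in (B)}.$$

**Lemma 7.** *With $C$ depending only on the elementary function and on $m$,*
$$\|A_{t_1}-S_{t_1}\|_2+\Big\|\max_{t_0\le t\le t_1}|S_t-J_t|\Big\|_2\le C\sqrt Q.$$

*Proof of the first bound.* Let $\zeta_k$ be the $k$-th term of $A_{t_1}-S_{t_1}$. We have $\sum_k|\zeta_k|\in L^2$ by (5) and (13), since the number of visits to a site between two times is a difference of profiles. By Cauchy–Schwarz,
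$$(A_{t_1}-S_{t_1})^2\le m\sum_{k,k'}\zeta_k\zeta_{k'}\mathbf 1\{e_k\equiv e_{k'}\bmod m\}.$$
The diagonal has expectation at most $CQ$. We show that the terms with $k<k'$ contribute zero.

If the excursion started at $k$ has ended by time $k'$, then $\zeta_k$ is known at time $k'$, while $\zeta_{k'}$ has conditional mean zero.

Otherwise the second excursion is nested in the first, and $e_{k'}\le e_k-m$. Given $\omega_k$, the conditional expectation of all factors other than $s^{e_k}(\xi_k)$ is then a function of $y_k$ and the spins to the left of $W^{e_k}$. The spins at time $k$ are integrated against $\pi$. In (B) this is stationarity. In (A) and (C) it is (3), because $t_0<k\le t_1$ means $y^-<y_k\le y^+$. The integral vanishes since $s^{e}$ has conditional mean zero.

*Proof of the second bound.* Write
$$[e,\sigma,G]=\sum_{t_0<k\le t}\mathbf 1\{e_k=e,\ \sigma_k=\sigma\}\,G(\xi_k,y_k).$$
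Omitting the superscript $e$, the contribution of $e\in I$ to $S_t-J_t$ is
$$\big([e,-,\varphi u]-[e+m,-,\varphi u]\big)-\big([e,-,\varphi'u]-[e+m,+,\varphi u]\big).$$
This telescopes into at most $2m+2$ differences. Up to sign, each has one of the forms
$$[x-\tfrac\sigma2,\sigma,G]-[x+\tfrac\sigma2,\sigma,G],\qquad[z-\tfrac12,+,\varphi u]-[z-\tfrac12,-,\varphi'u].$$
Here $e<x<e+m$, $G\in\{\varphi u,\varphi'u\}$, and $z$ is the site of the move defining $s^e$.

Each difference compares a function of the incoming state of a visit with a function of its outgoing state. These two functions have the same conditional mean given the visit.

- For the first form, this holds because the incoming and outgoing directions have the same odds. If $u$ depends on $y$, we are in case (A), so $x>0$ and $y$ does not change.
- For the second form, it follows from $\rho_z(\hat\xi)\varphi'(\hat\xi-v_z)=\varphi(\hat\xi)$ and the fact that $v_z$ does not affect $u$.

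Now sum one of these differences over $e\in I$. Up to two boundary terms, the result is $\sum_{t_0\le n<t}(f_n-f_n')$. Here $f_n$ is a function of $\omega_n$, $f'_n$ is a function of $\omega_{n+1}$, and they have a common conditional mean $\bar f_n$ given the visit at time $n$. At each time only one $e$ contributes. So by (3), or by stationarity in (B), the expected sum of the squares of these terms over $[t_0,t_1]$ is at most $CQ$. This also controls the boundary terms.

The terms $f'_n-\bar f_n$ are martingale differences forward from $t_0$. The terms $f_n-\bar f_n$ are martingale differences backward from $t_1$, because the trajectory recentred at $t_1$ has law $\mathbb P$. Doob's inequality in both directions completes the proof. ∎

### 4.3. Profiles at different heights decorrelate

**Proposition 8.** *For every $\varepsilon>0$, all $n\ge1$ and all finitely supported $\psi:\mathbb Z\to\mathbb R$,*
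$$\Big\|\sum_y\psi(y)\big(\Lambda_{(0,y)}(n)-y\big)\Big\|_2\le C_\varepsilon n^{3/4}\|\psi\|_{\ell^2}+(\varepsilon\sqrt n+C_\varepsilon)\|\psi\|_{\ell^1}.$$

*Proof.* Use case (A), with $y^+$ above the support of $\psi$. The walker is at $0$ at times $t_0$ and $t_1$. So the crossings counted by $J_{t_1}$ pair up into right excursions. An excursion to the right of $e$ does not change $\Phi^e$. Hence $J_{t_1}=0$, and $\|A_{t_1}\|_2\le C\sqrt Q$.

If $(0,y)$ and $(0,y')$ are visited in the same left excursion from $e$, their profiles agree at $e+\frac12$. By (5), this has probability at most $C(1+|y-y'|/\sqrt n)^{-2}$. By (3),
$$Q\le Cn\sum_{y,y'}\frac{|\psi(y)\psi(y')|}{(1+|y-y'|/\sqrt n)^{2}}\le Cn^{3/2}\|\psi\|_{\ell^2}^2.$$

The value of $s^e$ is constant during a left excursion from $e$. So as $y^-\to-\infty$,
$$A_{t_1}\to\sum_y\psi(y)\sum_{e\in I}s^e(\xi_{T(0,y)})\quad\text{almost surely}.$$
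By Fatou's lemma, the limit has $L^2$ norm at most $Cn^{3/4}\|\psi\|_{\ell^2}$. Each $\xi_{T(0,y)}$ has law $\pi$, so Lemma 6 finishes the proof. ∎

### 4.4. The displacement bound

**Proposition 9.** $\mathbb E\max_{0\le k\le t}X_k^2\le Ct^{4/3}$.

*Proof.* Fix one elementary function. We may assume that $t$ is large. Put $d=\lceil t^{2/3}\rceil$ and use the weights $\tau_k$. Then $\Phi^e\ge0$.

Let $\nu_l$ be the first time $n\ge0$ with $X_n=-l$. Steps to the right of $e$ do not change $\Phi^e$. So up to time $\nu_l$, all crossings cancel in pairs except the first crossing of each edge in $(-l,0)$. Thus
$$J_{\nu_l}=\sum_{-l<e<0}\Phi^e(\xi_0),\tag{14}$$
provided $\nu_l\le t_1$ and $I+m$ contains these edges. We will bound $J$ from above and the right side of (14) from below.

*Step 1: moments of the weights.* Call $e$ *active* at time $n$ if its last crossing time $k\le n$ was leftward and $n<k+\tau_k$. The active edges form an interval of at most $d$ edges starting at $X_n+\frac12$.

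By stationarity, the expected sum of a quantity over the edges active at time $0$ is half its expected sum over the $\tau_0$ steps of an excursion started from $(\frac12,-)$ with spins of law $\pi$.

Apply this to the remaining time $k+\tau_k-n$, which at time $0$ is at most $\chi$. With (13), we get
$$\int\mathbb E\,\tau_0^2\,d\pi\le4d\,\mathbb E\chi\le Cd^{5/2}.\tag{15}$$

Apply it next to $\varphi^e$. By reflection symmetry, the backward walk hits $\lfloor d/2\rfloor$ before $-\lfloor d/2\rfloor$ with probability $\frac12$. On that event, all edges in $(0,\lfloor d/2\rfloor)$ are active at time $0$. The average of $\varphi^e$ over these edges tends to $1$ in $L^1$. Hence, for large $d$,
$$\int\Phi^e\,d\pi\ge d/4.\tag{16}$$

*Step 2: upper bounds on $J$.* Let a star denote the maximum of the absolute value over $[0,t_1]$, and let $(\mathcal F_n)$ be the natural filtration. For $n\le t_1$,
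$$S_n=\mathbb E[A_n\mid\mathcal F_n]-\mathbb E[A_{t_1}-S_{t_1}\mid\mathcal F_n].$$
Doob's inequality and Lemma 7 give
$$\|J^*\|_2\le2\|A^*\|_2+C\sqrt Q.$$

In the definition of $A$, write $\tau_k$ as the number of times $n$ with $k\le n<k+\tau_k$, and exchange the sums. At each $n$, the contributing edges form a subinterval of the active edges. Their total is at most $2s_n^{\max}$ in absolute value, where
$$s^{\max}_n=\max_{l\le d}\Big|\sum_{X_n<e<X_n+l}s^e(\xi_n)\Big|.$$
We have $\|s^{\max}_n\|_4\le C\sqrt d$, both at deterministic times and at the times $T(q)$.

In case (B) with $t_1=t$, only times $n\le t+\chi'$ contribute, where $\chi'$ has the law of $\chi$. Minkowski's and Hölder's inequalities and (13) give $\|A^*\|_2\le Cd^2$. By (15), $Q\le Cd^4$. Therefore
$$\|J^*\|_2\le Cd^2\quad\text{in case (B)}.\tag{17}$$

In case (C), let $I+m$ be the edges in $(-d,0)$, and let $y^+=\lceil L\sqrt d\rceil$ with $L\ge1$. The contributing times are visits to points $q$ with $-2d-m\le x_q\le0$ and $0\le\Lambda_q(0)\le y^+$. Summing over $q$ in these columns and using (5),
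$$\|A^*\|_2\le C\sqrt d\sum_q\mathbb P\big(0\le\Lambda_q(0)\le y^+\big)^{1/4}\le CLd^2.$$
Also $Q\le CLd^4$. Therefore
$$\|J^*\|_2\le CLd^2\quad\text{in case (C)}.\tag{18}$$

*Step 3: block sums are not small.* Put
$$\Gamma_i=d^{-2}\sum_{-id<e<-(i-1)d}\Phi^e(\xi_0).$$
In case (C), the event $\nu_d>t_1$ forces $\Lambda_{(0,y^+)}(-d)=\Lambda_{(0,0)}(-d)$. By (5), this has probability at most $CL^{-6}$. By (14) and (18), with $L=\lambda^{1/4}$,
$$\mathbb P(\Gamma_1\ge\lambda)\le CL^{-6}+CL^2\lambda^{-2}\le C\lambda^{-3/2}\qquad(\lambda\ge1).$$
So $\Gamma_1$ is uniformly integrable in $d$. By (16), $\mathbb E\Gamma_1\ge\frac14$. Hence $\mathbb P(\Gamma_1\ge\frac18)\ge c>0$, uniformly in large $d$.

*Step 4: conclusion.* Each $\Gamma_i$ depends only on spins within distance $2d$ of its block. So the indicators $\mathbf 1\{\Gamma_i\ge\frac18\}$ are stationary and exponentially mixing, uniformly in $d$. The sixth-moment inequality for such sequences gives $c'>0$ with
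$$\mathbb P(\Gamma_1+\dots+\Gamma_k<c'k)\le Ck^{-3}.$$
By (14) in case (B),
$$\mathbb P\Big(\min_{0\le n\le t}X_n\le-kd\Big)\le Ck^{-3}+\mathbb P(J^*\ge c'kd^2).$$
Multiply by $k$, sum over $k$, and use (17). This gives $\mathbb E(\min_{0\le n\le t}X_n)^2\le Cd^2$. Reflection gives the same bound for the maximum. ∎

## 5. The profiles converge to coalescing Brownian motions

For $q=(x,y)\in\mathbb R^2$, put
$$q_N=(\lfloor xN\rfloor,\lfloor y\kappa\sqrt N\rfloor),\qquad B_q^N(t)=\frac{\Lambda_{q_N}(tN)}{\kappa\sqrt N},$$
with linear interpolation.

**Proposition 10.** *The paths $B_q^N|_{[x_q,\infty)}$, for any finite set of points $q$, converge jointly to coalescing Brownian motions.*

*Proof.* *Subsequential limits.* Each $B_q^N$ converges to a two-sided Brownian motion through $q$.

If $q'$ is close enough to $q$, then with high probability both profiles lie between those of $q\pm(0,\delta)$. The difference of these two bounding profiles is nonnegative, tight in the locally uniform topology, and has mean $2\delta+o(1)$. So $q\mapsto B^N_q$ is asymptotically equicontinuous in probability.

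It follows that along a subsequence all finite families converge. The limit family $(B_q)$ is continuous in probability, translation invariant in law, and any two of its members are ordered. It remains to identify its forward paths.

*Two-point estimates.* Put
$$\Delta_t(y)=B_{(0,y)}(t)-y,\qquad c_t(y)=\mathbb E[\Delta_t(0)\Delta_t(y)].$$
For $|y|\le\sqrt t$, the gap $|B_{(0,y)}(t)-B_{(0,0)}(t)|$ has mean $|y|$ and third moment at most $Ct^{3/2}$. By Cauchy–Schwarz,
$$\|\Delta_t(y)-\Delta_t(0)\|_2\le C\big(|y|/\sqrt t\big)^{1/4}\sqrt t.\tag{19}$$

Proposition 8 passes to the limit for step functions, and then by density for all $\psi\in L^1\cap L^2$:
$$\Big\|\int\psi(y)\Delta_t(y)\,dy\Big\|_2\le C_\varepsilon t^{3/4}\|\psi\|_2+\varepsilon\sqrt t\,\|\psi\|_1.\tag{20}$$
Take $\psi=\operatorname{sign}(c_t)\mathbf 1_{[-L,L]}$ and pair with $\Delta_t(0)$. This gives
$$\int_{-L}^L\frac{|c_t(y)|}t\,dy\to0\quad\text{as }t\to0.\tag{21}$$

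We must also rule out perfect correlation at exceptional distances. Suppose $|y|\ge\sqrt t$ and $\delta\le1$. Let $\psi$ be the uniform probability density on $\bigcup_{i=0}^{k-1}[iy,\,iy+\delta\sqrt t]$. Translation invariance, (19) and (20) give
$$\sqrt t=\|\Delta_t(0)\|_2\le\big(C_\varepsilon(k\delta)^{-1/2}+\varepsilon+C\delta^{1/4}\big)\sqrt t+k\,\|\Delta_t(y)-\Delta_t(0)\|_2.$$
Choose $\varepsilon$ and $\delta$ small, and then $k$ large, so that the bracket is at most $\frac12$. We obtain $c>0$ such that
$$c_t(y)\le(1-c)\,t\qquad\text{whenever }|y|\ge\sqrt t.\tag{22}$$

*Martingale structure.* Let $\mathcal G_a=\sigma(B_q(t):x_q\le t\le a)$. Pass to the limit in Proposition 5, and then let $\delta,\varepsilon\to0$, using continuity in probability. This shows that $\mathcal G_a$ is independent of the forward paths starting on the line $x=a$.

Let $x_p\le a$. On the event $B_p(a)\in[i\delta,(i+1)\delta)$, the path $B_p$ lies between $B_{(a,(i-1)\delta)}$ and $B_{(a,(i+2)\delta)}$. Let $\delta\to0$ and use (19). For $x_p,x_q\le a$, we find that $B_p$ and $B_q$ are $(\mathcal G_a)$-martingales and that
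$$\mathbb E\big[(B_p(a+t)-B_p(a))(B_q(a+t)-B_q(a))\mid\mathcal G_a\big]=c_t(G_a),\qquad G=B_q-B_p.$$
The martingale $G$ does not change sign, so it is absorbed at zero.

Write $d\langle B_p,B_q\rangle_a=b_a\,da$, where $|b_a|\le1$. By Lebesgue differentiation, $c_t(G_a)/t\to b_a$ locally in $L^1(da\otimes d\mathbb P)$.

By (22), $b_a\le1-c$ on $\{G_a\ne0\}$. So $d\langle G\rangle_a\ge2c\,da$ there. By the occupation times formula, the expected occupation measure of $G$ over a bounded interval is absolutely continuous away from zero. Now (21) forces $b_a=0$ on $\{G_a\ne0\}$.

The paths are therefore Brownian motions in a common filtration, with zero covariation before they meet, and equal afterwards. Lévy's theorem, applied between successive starting and meeting times, identifies them as coalescing Brownian motions. This martingale characterization is standard; see [NT]. ∎

## 6. Proof of Theorem 2

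**Tightness of the curves.** The process $(X_n,H_n)$ has stationary increments. Proposition 9 and Kolmogorov's criterion give tightness of the first coordinate of $\gamma^N$.

If $\max_{0\le k\le t}|X_k|<l$, then $h_t(l)=h_0(l)$. So $|H_t|$ is bounded by the oscillations of $h_0$ and $h_t$ on $[-l,l]$. Taking $l=\lceil Lt^{2/3}\rceil$ and using (5) and Proposition 9,
$$\mathbb P(|H_t|>\lambda t^{1/3})\le CL^{-2}+C_p(\sqrt L/\lambda)^p.$$
With $L=\lambda^{9/5}$ and $p$ large, this is $O(\lambda^{-18/5})$. Hence $\mathbb E|H_t|^{7/2}\le Ct^{7/6}$, and the second coordinate is tight as well.

**Tightness of the visiting times.** Let $y>0$. The time spent at $x$ between times $0$ and $T(0,y)$ is $\Lambda_{(0,y)}(x)-\Lambda_{(0,0)}(x)$, which has mean $y$. Thus
$$\mathbb P(T(0,y)>t)\le Ct^{4/3}l^{-2}+(2l+1)\,y/t\qquad\text{for every }l\ge1.$$
It follows that $T(0,y)/y^3$ is tight. The same holds for negative $y$.

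By (4) and (5), a point in range is visited between the times $T(0,\pm\lceil K'\sqrt N\rceil)$ with high probability when $K'$ is large. So
$$\mathcal T^N(q)=\frac{T(q_N)}{\kappa N^{3/2}}$$
is tight, uniformly over $q$ in bounded sets.

**Identification.** Let $p_1,p_2,\dots$ be independent points with a positive continuous density $f$ on $\mathbb R^2$, independent of the walk. Take a joint subsequential limit of $\gamma^N$, the paths from $0$ and the $p_i$, and the times $\mathcal T^N(p_i)$. Call the limiting curve $\tilde\gamma$ and the limiting times $t_i$. Then $\tilde\gamma(t_i)=p_i$.

By Proposition 10, the paths form the skeleton of a Brownian web. By (4), the order in which $0,p_1,p_2,\dots$ are visited converges to $\prec$, since ties have probability zero.

The number $\mathcal T^N(p_i)$ is the signed area of the rescaled lattice cells visited between $0$ and $p_i$. By the two tightness statements, these cells lie in $[-L,L]^2$ with high probability when $L$ is large.

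The area of their union $E$ within this square is approximated by
$$\frac1k\sum_{l\le k}\frac{\mathbf 1\{p_l\in E\cap[-L,L]^2\}}{f(p_l)},$$
with $L^2$ error $O_L(k^{-1/2})$, uniformly in $N$. The same approximation holds for the web. Letting $N$, then $k$, then $L$ tend to infinity gives $t_i=\mathcal T(p_i)$.

In any fixed time interval, $\gamma^N$ visits cells whose total area tends to the length of the interval. These cells lie in a tight region. So with probability tending to one as $k\to\infty$, uniformly in large $N$, the curve visits one of $p_1,\dots,p_k$ during that interval. Hence the $t_i$ are dense in $\mathbb R$.

Both $\tilde\gamma$ and $\gamma$ are continuous and send $\mathcal T(p_i)$ to $p_i$, so they coincide. This proves the convergence in part 3 under $\mathbb P$. The upper bound in part 1 is Proposition 9. The lower bound follows from Fatou's lemma, since $\mathcal X_1$ is nondegenerate.

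**Absolutely continuous laws.** Let $\varrho$ be a density with respect to $\mathbb P$, and let $G$ be a bounded Lipschitz functional of the curve on a compact time interval. Recentring the trajectory at a fixed time changes $G(\gamma^N)$ by $o(1)$ in probability. So in $\mathbb E[\varrho\,G(\gamma^N)]$ we may replace $\varrho$ by the average of $k$ of its time shifts. By Lemma 3, this average tends to $1$ in $L^1$ as $k\to\infty$. This completes part 3.

**The full web.** The discrete paths do not cross. By [FINR, Proposition B.2] their collections are tight. By Proposition 10, every limit contains the closure $\mathcal W$ of the skeleton, which is a Brownian web [FINR, Theorem 2.1].

Conversely, for large $k$, with high probability every lattice point in a bounded rescaled region is visited within a short time of one of $p_1,\dots,p_k$. By tightness of $\gamma^N$, the two points are then close, and their profiles coincide outside a short interval. So every limit path with a finite starting point lies in $\mathcal W$.

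The restriction of a discrete path to a later lattice abscissa is again a discrete path, so limits are closed under restriction. Since limit paths cannot cross the skeleton, each remaining one is either identically $\pm\infty$ or a limit of its restrictions with finite starting points. These paths also lie in $\mathcal W$. This proves part 2. ∎
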